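\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\alph{enumi})}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\law}{\overset{d}{=}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Complex Bessel Processes, the Tip of SLE\\ and the Hard Edge of $\beta$-Ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, for every $\kappa>0$, the law of the tip of SLE$_\kappa$ at a fixed capacity time, which is the law of a complex Bessel process started from zero. It is given by two Gaussian series whose coefficients come from the hard edge of the Laguerre $\beta$-ensemble with $\beta=4/\kappa$. A similar series gives the time at which SLE$_\kappa(\rho)$ hits or swallows an interior point. The proofs turn the Loewner flow of one point into a conditionally Gaussian process whose covariance is the inverse of the stochastic Bessel operator. For $\kappa=4n$ the hard edge can be replaced by an $n\times n$ random matrix. This yields elementary densities for the tips of SLE$_4$ and SLE$_8$, and the exact probability that a point lies in the SLE$_8$ hull at a given time.
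\end{abstract}

\section{Introduction and results.}

This article computes the distribution of complex Bessel processes. These processes describe the tip of Schramm--Loewner evolutions (SLE), and their distribution turns out to be governed by random matrices, see Theorem \ref{tip} below.

\subsection{Real Bessel Processes and the Hard Edge}

We start with the classical real case and with the facts on random matrices that we need. For real $d>0$, we write $\chi_d^2$ for a gamma variable of shape $d/2$ and scale $2$, and $\chi_d$ for its square root.

Consider a Bessel process of dimension $\delta<2$ started at $x>0$, and put $\nu=1-\delta/2$. It is a time change of $x\exp(W_r-\nu r)$, where $W$ is a Brownian motion, and its hitting time of zero is distributed as
\begin{equation}\label{real}
x^2\int_0^\infty e^{2(W_r-\nu r)}\,dr\ \law\ \frac{x^2}{\chi^2_{2\nu}},
\end{equation}
see \cite{Duf}. Our results extend this identity to complex processes.

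Given $\beta,\nu>0$, the Laguerre $\beta$-ensemble is the law on $0<\lambda_1<\dots<\lambda_N$ with density proportional to
\begin{equation}\label{laguerre}
\prod_{j<k}(\lambda_k-\lambda_j)^\beta\prod_k\lambda_k^{\nu-1}e^{-\lambda_k/2}.
\end{equation}
Let $J_N$ be the $N\times N$ lower bidiagonal matrix with diagonal entries $a_j$ and subdiagonal entries $-b_j$, where the $a_j,b_j$ are independent and
\[
a_j\law\chi_{2\nu+\beta(N-j)},\qquad b_j\law\chi_{\beta(N-j)}.
\]
Dumitriu and Edelman \cite{DE} proved that the eigenvalues of $L_N=J_NJ_N^{T}$ have the law \eqref{laguerre}. They also proved that the squared first coordinates $w_1,\dots,w_N$ of its unit eigenvectors are independent of the eigenvalues and have the Dirichlet$(\beta/2,\dots,\beta/2)$ law.

Ram\'irez and Rider \cite{RR} showed that $(\beta N\lambda_k)_{k\ge1}$ converges as $N\to\infty$, in the sense of finite dimensional distributions, to a sequence
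\[
0<\Lambda_1<\Lambda_2<\cdots,\qquad \sum_k\Lambda_k^{-1}<\infty .
\]
We call it the \emph{hard edge} with parameters $(\beta,\nu)$. It is $\beta^2$ times the spectrum of their stochastic Bessel operator with parameter $a=2\nu/\beta-1$. Throughout the paper, $G_k$ are standard Gaussian variables and $R_k$ are $\chi_\beta$ variables, all independent of each other and of the hard edge.

\subsection{Complex Bessel Processes and SLE}

Fix $\kappa>0$ and set
\[
\beta=4/\kappa .
\]
Let $\HH$ be the upper half plane and $B$ a standard Brownian motion. SLE$_\kappa$ is the Loewner chain
\[
\partial_tg_t(z)=\frac{2}{g_t(z)-U_t},\qquad g_0(z)=z,
\]
driven by $U=\sqrt\kappa B$. We denote its hulls by $K_t$ and put $F(z)=g_1^{-1}(z+U_1)$. The chain is generated by a curve $\gamma$, and $\gamma(1)=\lim_{\epsilon\to0}F(i\epsilon)$ almost surely \cite{RS,LSW}. By scaling, $\gamma(t)\law\sqrt t\,\gamma(1)$. The map $F$ has the same law \cite{RS} as the time one map of the flow
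\begin{equation}\label{reverse}
dZ_t=\sqrt\kappa\,dB_t-\frac{2}{Z_t}\,dt,\qquad Z_0\in\HH .
\end{equation}
Here $Z/\sqrt\kappa$ is a complex Bessel process of dimension $\delta=1-\beta$. Shekhar and Margarint \cite{SM} showed that for $\delta<0$ it can be started from the origin, and that $Z_1$ then has the law of $\gamma(1)$.

What is this law? The argument of $Z$ has an explicit limiting law when it is observed at suitable random times, see \cite{Law,LMN}. At a deterministic time much less is known. Butkovsky, Margarint and Yuan \cite{BMY} characterized the density of $\gamma(1)$ as the solution of a partial differential equation. They also found when the negative even moments of $\im\gamma(1)$ are finite, and computed the first two of them. To our knowledge, the law itself has not been identified for any $\kappa>0$. Our first result identifies it for all $\kappa$. Define
\begin{equation}\label{SV}
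S=\sum_{k\ge1}\frac{R_kG_k}{\sqrt{\Lambda_k}},\qquad V=1+\beta\sum_{k\ge1}\frac{G_k^2}{\Lambda_k}.
\end{equation}
Both series converge almost surely.

\begin{theorem}\label{tip}
Let $\kappa>0$.
\begin{enumerate}
\item Take the hard edge with parameters $\beta=4/\kappa$ and $\nu=\beta+\frac12$. Then for bounded measurable $f$,
\begin{equation}\label{tiplaw}
\E f(\gamma(1))=\E\left[\frac{1+S^2}{V}\,f\left(\frac{2(S+i)}{\sqrt V}\right)\right].
\end{equation}
Moreover, $\im\gamma(1)\law2/\sqrt V$.
\item More generally, let $p<\beta+\frac12$, take $\nu=\beta+\frac12-p$, and set $\zeta=p-\frac{p^2}{2\beta}$ and $q=\zeta+\frac p\beta$. Then for continuous $f$ with compact support in $\HH$,
\[
\lim_{\epsilon\to0}\epsilon^{-\zeta}\,\E\bigl[|F'(i\epsilon)|^{q}f(F(i\epsilon))\bigr]
=\E\left[\frac{(1+S^2)^{1-p/2}}{V}\left(\frac V4\right)^{\zeta/2}f\left(\frac{2(S+i)}{\sqrt V}\right)\right].
\]
\end{enumerate}
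\end{theorem}

The exponents $q$ and $\zeta$ are those of the derivative estimates in \cite{RS,Law,SM}, and part (b) identifies the limiting measure behind these estimates. The critical value of $p$ in \cite{Law} is the value at which $\nu$ vanishes.

The proof has two steps. After a time change, the imaginary part $Y$ of $Z$ is deterministic and the real part $X$ has the noise term $\sqrt{X^2+Y^2}\,dW$. We split this term as $X\,dW+Y\,dW'$. The device is taken from the proof of Bougerol's identity in \cite{ADY}. Given $W$, the process $X$ is then Gaussian, and the capacity time is a quadratic form in $X$. The second step is to recognize the covariance of $X$ as the inverse of the stochastic Bessel operator, and to diagonalize it by means of the matrices $J_N$.

The method also applies to the forward flow. Let $z=x+iy\in\HH$, and let SLE$_\kappa(\rho)$ with force point $z$ be the chain driven by
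\[
dU_t=\sqrt\kappa\,dB_t+\re\frac{\rho}{U_t-g_t(z)}\,dt ,\qquad U_0=0,
\]
see \cite{SW}. It is defined up to the time $T_z$ at which $\im g_t(z)$ reaches zero, that is, until $z$ is hit or swallowed. Our second result is the complex version of \eqref{real}.

\begin{theorem}\label{life}
Let $\kappa>0$.
\begin{enumerate}
\item Let $\rho<\kappa/2-2$, and take the hard edge with parameters $\beta=4/\kappa$ and $\nu=\frac12-\frac{2+\rho}{\kappa}$. Then
\begin{equation}\label{lifelaw}
T_z\ \law\ \frac{y^2}{4}+\frac1\kappa\sum_{k\ge1}\frac{(xR_k+yG_k)^2}{\Lambda_k}.
\end{equation}
\item Let $f_z$ be the density of $T_z$ for $\rho=-8$. Then $\gamma(1)$ has the density
\begin{equation}\label{density}
\frac{\Gamma(1+\beta)}{2\sqrt\pi\,\Gamma(\frac12+\beta)}\left(\frac{y}{|z|}\right)^{2\beta}f_z(1).
\end{equation}
\end{enumerate}
\end{theorem}

For $\rho=0$ and $\kappa>4$, part (a) computes $\PP[z\in K_t]$. For $\rho=\kappa-8$ and $\kappa<8$, it computes the function $\PP[T_z\le t]$ which Lawler and Sheffield \cite{LS} use to construct the natural parametrization. The relation in part (b) between the tip and SLE$_\kappa(-8)$ goes back to Zhan \cite{Zhan}. We include a short proof, which also gives the constant.

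\begin{remark}
Integrating over $R_k$ and $G_k$ in \eqref{lifelaw} gives, for $s\ge0$,
\[
\E e^{-sT_z}=e^{-sy^2/4}\,\E\prod_{k\ge1}\left(1+\frac{2sy^2}{\kappa\Lambda_k}\right)^{(\beta-1)/2}\left(1+\frac{2s|z|^2}{\kappa\Lambda_k}\right)^{-\beta/2}.
\]
For $\kappa=2$ the hard edge is the determinantal process with the Bessel kernel of order $\nu-1$, see \cite{For}. The last expectation is then a Fredholm determinant.
\end{remark}

When $\kappa$ is a multiple of $4$, the infinite spectrum can be replaced by a finite matrix.

\begin{theorem}\label{finite}
Let $\kappa=4n$ with $n\in\{1,2,\dots\}$, so that $\beta=1/n$. With $\rho$ and $\nu$ as in Theorem \ref{life}-(a),
\begin{equation}\label{finitelaw}
T_z\ \law\ \frac{y^2}{4}+\frac1\kappa\Bigl(x^2(L_n^{-1})_{11}+y^2\tr L_n^{-1}\Bigr).
\end{equation}
With $\nu=\frac12+\frac1n$ instead, $\im\gamma(1)\law2\bigl(1+\frac1n\tr L_n^{-1}\bigr)^{-1/2}$.
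\end{theorem}

On the random matrix side, this is a duality of the kind studied in \cite{Kan,Des}, and it is related to the results of \cite{AN}. We prove it directly. The cases $n=1,2$ are the two values of $\kappa$ at which SLE changes phase, and there the answers are elementary.

\begin{corollary}[SLE$_4$ and SLE$_8$]\label{closed}
Write $w=4-y^2$. The densities below are supported on $0<y<2$.
\begin{enumerate}
\item Let $\kappa=4$. For $\rho<0$ we have $T_z\law\frac{y^2}4+\frac{|z|^2}{4\chi^2_{-\rho/2}}$. The tip $\gamma(1)$ has the density
\[
\frac{y^2|z|^2}{\pi w^3}\exp\left(-\frac{|z|^2}{2w}\right).
\]
\item Let $\kappa=8$. For $y^2<4t$,
\[
\PP[z\in K_t]=\PP\left[\chi^2_{1/2}\ge\frac{(|z|+y)^2}{8t-2y^2}\right].
\]
With $h=(|z|+y)^2/(4w)$, the tip $\gamma(1)$ has the density
\[
\frac{y\,h^{5/4}e^{-h}}{\Gamma(5/4)\,|z|\,w}\left(1+\frac{y|z|(4h-5)}{2(|z|+y)^2}\right).
\]
\end{enumerate}
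\end{corollary}

For example, the Lawler--Sheffield function of SLE$_4$ is $\exp(-|z|^2/(8t-2y^2))$ for $y^2<4t$.

For general $\kappa$ we obtain all the finite negative even moments of the height of the tip. For a box $(i,j)$ of a partition $\mu$, let $\mathsf a=\mu_i-j$ and $\mathsf l=\mu_j'-i$ be its arm and leg lengths.

\begin{corollary}[Moments]\label{moments}
Let $m\ge1$ be an integer, $\kappa<8/(2m-1)$ and $\theta=2/\kappa$. Then
\[
\E\left[\left(\frac{4}{(\im\gamma(1))^2}-1\right)^{m}\right]
=m!\,\theta^m\sum_{|\mu|=m}\ \prod_{(i,j)\in\mu}
\frac{j-\frac12-\theta(i-1)}{(\mathsf a+\theta\mathsf l+1)(\mathsf a+\theta\mathsf l+\theta)\bigl(\theta(i+1)+\frac12-j\bigr)}.
\]
\end{corollary}

The case $m=1$ reads $\E(\im\gamma(1))^{-2}=2/(8-\kappa)$. This case and the case $m=2$ are the ones computed in \cite{BMY}.

For general $\kappa$, our description of the tip is an identity in law and we do not have an elementary density. The method also follows a single point of the flow. We do not know whether the joint law of several points has a description by random matrices.

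\section{Proof of Theorem \ref{tip}.}\label{sec-tip}

Let $W$ and $W'$ be independent Brownian motions. For $\beta,\nu>0$ define
\begin{equation}\label{kernel}
\xi_r=W_r-\nu r,\qquad \phi(r)=e^{\xi_r},\qquad M(r,s)=e^{\xi_r-\xi_s-\beta s/2}\,\mathbf 1_{\{s<r\}},\qquad r,s\ge0 .
\end{equation}
We regard $M$ as an integral operator on $L^2(0,\infty)$. It acts on the white noise $\dot W'$ through Wiener integrals, taken conditionally on $W$:
\[
(M\dot W')(r)=\int_0^rM(r,s)\,dW'_s,\qquad (M^*\dot W')(s)=\int_s^\infty M(r,s)\,dW'_r .
\]
Likewise $\langle\phi,\dot W'\rangle=\int_0^\infty\phi\,dW'$. Theorems \ref{tip} and \ref{life} both rest on the next proposition, which is proved in Section \ref{sec-prop}.

\begin{proposition}\label{spectral}
Almost surely $\phi\in L^2(0,\infty)$ and $M$ is Hilbert--Schmidt. With the hard edge of parameters $(\beta,\nu)$, the following holds.
\begin{enumerate}
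\item For $x,y\in\R$, we have $\displaystyle\|x\phi+yM\dot W'\|^2\law\sum_k\frac{(xR_k+yG_k)^2}{\Lambda_k}$.
\item With $S$ and $V$ as in \eqref{SV}, we have $\bigl(\langle\phi,\dot W'\rangle,\ 1+\beta\|M^*\dot W'\|^2\bigr)\law(S,V)$.
\end{enumerate}
\end{proposition}

We will also use a time change. For $c\in\R$ and $\sigma\in\{-1,1\}$, consider the equation for $Z=X+iY\in\HH$ given by
\begin{equation}\label{general}
dX_t=\frac{\kappa c\,X_t}{|Z_t|^2}\,dt+\sqrt\kappa\,dB_t,\qquad dY_t=\frac{2\sigma Y_t}{|Z_t|^2}\,dt .
\end{equation}

\begin{lemma}\label{clock}
Suppose that $\hat Z=\hat X+i\hat Y$ starts in $\HH$ at time $r_0$ and satisfies, for $r\ge r_0$,
\begin{equation}\label{hat}
d\hat X_r=c\hat X_r\,dr+|\hat Z_r|\,d\tilde W_r,\qquad d\hat Y_r=\frac{\sigma\beta}{2}\hat Y_r\,dr,
\end{equation}
where $\tilde W$ is a Brownian motion. Put $t(r)=\kappa^{-1}\int_{r_0}^r|\hat Z_s|^2ds$ and $Z_{t(r)}=\hat Z_r$. Then $Z$ has the law of the solution of \eqref{general}, and $t(\infty)$ is its lifetime in $\HH$. The same is true if $|\hat Z|\,d\tilde W$ is replaced by $\hat X\,dW+\hat Y\,dW'$.
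\end{lemma}

\begin{proof}
The martingale part of $\hat X$ has quadratic variation $\kappa t(r)$, so the Dambis--Dubins--Schwarz theorem shows that $Z$ solves \eqref{general}. Here we used $\kappa\beta=4$. As $r\to\infty$, $\hat Y_r$ tends to $0$ or $\infty$, so $Z$ leaves every compact subset of $\HH$. The coefficients of \eqref{general} are smooth on $\HH$, which gives uniqueness in law. The last claim follows from L\'evy's characterization of Brownian motion.
\end{proof}

Fix $p<\beta+\frac12$ and $\nu=\beta+\frac12-p$. Let $Z^\epsilon$ be the solution of \eqref{general} with $\sigma=1$, $c=p-\beta/2$ and $Z_0^\epsilon=i\epsilon$. For $p=0$ this is the flow \eqref{reverse}.

\begin{lemma}\label{entrance}
As $\epsilon\to0$, $Z_1^\epsilon$ converges in law to a variable $Z_1\in\HH$. The expectation $\E f(Z_1)$ equals the right hand side of \eqref{tiplaw}, computed with the present value of $\nu$, and $\im Z_1\law2/\sqrt V$.
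\end{lemma}

\begin{proof}
Take $W$ and $W'$ to be two-sided, put $\eta_r=W_r-\nu r$ for $r\in\R$, and define
\begin{equation}\label{stationary}
Q_r=\int_{-\infty}^re^{\eta_r-\eta_s}\,dW'_s,\qquad \hat Z_r=e^{\beta r/2}(Q_r+i),\qquad t(r)=\frac1\kappa\int_{-\infty}^r|\hat Z_s|^2ds .
\end{equation}
The process $Q$ is stationary, and It\^o's formula gives
\begin{equation}\label{Q}
dQ_r=(\tfrac12-\nu)Q_r\,dr+Q_r\,dW_r+dW'_r .
\end{equation}
Hence $\hat Z$ is as in Lemma \ref{clock}, with $\sigma=1$ and $c=\frac12-\nu+\frac\beta2=p-\frac\beta2$.

We first identify the law of $(Q_0,t(0))$. The process $\xi_s=-\eta_{-s}$, $s\ge0$, is a Brownian motion with drift $-\nu$. Build $\phi$ and $M$ from this $\xi$, and let $W''_s=-W'_{-s}$. Then for $r\ge0$,
\[
\hat X_{-r}=e^{-\beta r/2}\int_r^\infty e^{\xi_s-\xi_r}\,dW''_s=(M^*\dot W'')(r),\qquad Q_0=\langle\phi,\dot W''\rangle .
\]
Since $\int_{-\infty}^0\hat Y_s^2\,ds=1/\beta$, Proposition \ref{spectral}-(b) gives
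\begin{equation}\label{pair}
(Q_0,\,t(0))\law(S,\,V/4).
\end{equation}
In particular $t(\cdot)$ is finite. It is then an increasing homeomorphism of $\R$ onto $(0,\infty)$, and we can define $Z$ by $Z_{t(r)}=\hat Z_r$.

Next we prove convergence. Let $r_\epsilon=\frac2\beta\log\epsilon$. Define $\hat Z^\epsilon$ and $t^\epsilon$ as in \eqref{stationary}, with both lower limits $-\infty$ replaced by $r_\epsilon$. By Lemma \ref{clock}, the time change of $\hat Z^\epsilon$ is a copy of $Z^\epsilon$. For $r\ge r_\epsilon$,
\[
\hat Z_r-\hat Z^\epsilon_r=e^{\beta r/2}\,e^{\eta_r-\eta_{r_\epsilon}}\,Q_{r_\epsilon}.
\]
Fix $r_1\in\R$ and put $\nu'=\min(\nu,\beta/4)$. Almost surely $W_r-W_{r_\epsilon}=o(|r_\epsilon|)$ uniformly in $r\in[r_\epsilon,r_1]$. On this interval, therefore,
\[
|\hat Z_r-\hat Z_r^\epsilon|\le|Q_{r_\epsilon}|\,e^{\nu'r_\epsilon+o(|r_\epsilon|)}\,e^{(\beta/2-\nu')r}.
\]
The law of $Q_{r_\epsilon}$ does not depend on $\epsilon$. So the difference tends to zero in probability, both uniformly and in $L^2(r_\epsilon,r_1)$. It follows that $t^\epsilon\to t$ and $\hat Z^\epsilon\to\hat Z$ locally uniformly in probability, and hence $Z_1^\epsilon\to Z_1$ in probability.

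It remains to pass from the level $\im Z=1$ to the time $t=1$. By stationarity of $Q$, for each $u\in\R$,
\begin{equation}\label{scaling}
\bigl(\hat Z_{r+u},\,t(r+u)\bigr)_{r\in\R}\law\bigl(e^{\beta u/2}\hat Z_r,\ e^{\beta u}t(r)\bigr)_{r\in\R}.
\end{equation}
Thus $Z_t\law\sqrt t\,Z_1$. For $f\ge0$, the substitution $t=t(r)$ and \eqref{scaling} give
\begin{align*}
\E f(Z_1)=\E\int_1^ef\Bigl(\frac{Z_t}{\sqrt t}\Bigr)\frac{dt}{t}
&=\int_\R\E\left[\mathbf 1_{\{1\le t(r)\le e\}}\,f\Bigl(\frac{\hat Z_r}{\sqrt{t(r)}}\Bigr)\frac{|\hat Z_r|^2}{\kappa t(r)}\right]dr\\
&=\E\left[f\Bigl(\frac{\hat Z_0}{\sqrt{t(0)}}\Bigr)\frac{|\hat Z_0|^2}{\kappa t(0)}\int_\R\mathbf 1_{\{1\le e^{\beta r}t(0)\le e\}}\,dr\right].
\end{align*}
The inner integral equals $1/\beta$. Together with \eqref{pair}, this is the asserted formula. Finally, $\im Z_1>y$ if and only if $t(\frac2\beta\log y)<1$. By \eqref{scaling} and \eqref{pair}, this event has probability $\PP[y^2V/4<1]$.
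\end{proof}

\begin{proof}[Proof of Theorem \ref{tip}-(a)]
Take $p=0$. Then $Z_1^\epsilon\law F(i\epsilon)$ and $F(i\epsilon)\to\gamma(1)$, so the claim is Lemma \ref{entrance}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tip}-(b)]
Let $Z=X+iY$ be the flow \eqref{reverse} started at $i\epsilon$, and let $Z'$ be its derivative in the starting point. We have
\[
d\log Z'=\frac{2\,dt}{Z^2},\qquad d\log Y=\frac{2\,dt}{|Z|^2},\qquad d\log Z=-\frac{(2+\kappa/2)\,dt}{Z^2}+\frac{\sqrt\kappa\,dB}{Z}.
\]
By It\^o's formula, the process $\mathcal N=|Z'|^qY^{\zeta-p}|Z|^p$ satisfies
\[
d\mathcal N=p\sqrt\kappa\,\mathcal N\,X|Z|^{-2}\,dB,\qquad \mathcal N_0=\epsilon^\zeta .
\]
This is the martingale of \cite{RS} and \cite{Law}. It is a true martingale because $|X|/|Z|^2\le1/\epsilon$. Weighting by $\mathcal N_1/\mathcal N_0$ adds the drift $p\kappa X/|Z|^2$ to $X$, and so turns $Z$ into $Z^\epsilon$ on $[0,1]$. Hence
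\[
\epsilon^{-\zeta}\,\E\bigl[|F'(i\epsilon)|^qf(F(i\epsilon))\bigr]=\E\bigl[(\im Z_1^\epsilon)^{p-\zeta}\,|Z_1^\epsilon|^{-p}f(Z_1^\epsilon)\bigr].
\]
On the right we have a bounded continuous function of $Z_1^\epsilon$, and Lemma \ref{entrance} gives the limit.
\end{proof}

\section{Proof of Proposition \ref{spectral}.}\label{sec-prop}

We approximate $(\phi,M)$ by the matrix model. Identify the basis vector $e_j$ of $\R^N$ with $\sqrt N\,\mathbf 1_{I_j}\in L^2(0,1)$, where $I_j=(\frac{j-1}N,\frac jN]$. Identify $L^2(0,1)$ with $L^2(0,\infty)$ by the unitary map sending $h$ to the function $r\mapsto\sqrt{\beta e^{-\beta r}}\,h(1-e^{-\beta r})$. Define
\[
\phi_N=J_N^{-1}e_1,\qquad M_N=(\beta N)^{-1/2}J_N^{-1},
\]
with $M_N$ extended by zero on the orthogonal complement of $\R^N$. The convergence of $M_N$ below is essentially the main step of \cite{RR}. We give a proof because we need it jointly with the convergence of $\phi_N$.

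\begin{lemma}\label{HS}
Almost surely $\phi\in L^2$ and $M$ is Hilbert--Schmidt. The pair $(\phi_N,M_N)$ converges in law to $(\phi,M)$ for the $L^2$ and Hilbert--Schmidt norms.
\end{lemma}

\begin{proof}
Put $\xi_j^N=\sum_{i<j}\log(b_i/a_i)$. Solving the bidiagonal system gives
\begin{equation}\label{inverse}
(J_N^{-1})_{jk}=a_j^{-1}e^{\xi^N_j-\xi^N_k}\,\mathbf 1_{\{k\le j\}}.
\end{equation}
In terms of the digamma function $\psi$, the variable $\log\chi_d$ has mean $\frac12(\log2+\psi(d/2))$ and variance $\frac14\psi'(d/2)$. Its fourth central moment is $O(d^{-2})$ for large $d$. With $m=N-i$, it follows that $\log(b_i/a_i)$ has
\[
\text{mean }-\frac{\nu}{\beta m}+O(m^{-2}),\qquad\text{variance }\frac1{\beta m}+O(m^{-2}),
\]
and fourth central moment $O(m^{-2})$.

Let $r(u)=-\beta^{-1}\log(1-u)$. By the functional central limit theorem for triangular arrays, $\xi^N_{\lceil Nu\rceil}$ converges in law to $\xi_{r(u)}$, locally uniformly in $u\in[0,1)$. Also $a^2_{\lceil Nu\rceil}/N\to\beta(1-u)$ locally uniformly in probability. Fix $\varepsilon>0$. By \eqref{inverse}, the function $\phi_N(u)$ and the kernel $M_N(u,v)$, restricted to $u\le1-\varepsilon$, converge jointly in law in $L^2$ to
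\[
\frac{e^{\xi_{r(u)}}}{\sqrt{\beta(1-u)}}\qquad\text{and}\qquad\frac{e^{\xi_{r(u)}-\xi_{r(v)}}}{\beta\sqrt{1-u}}\,\mathbf 1_{\{v<u\}}.
\]
Under our unitary map these are $\phi$ and $M$.

We now bound the part $u>1-\varepsilon$. Let $m_j=N-j+1$, $r_j=\beta^{-1}\log(N/m_j)$ and $\alpha=\min(2\nu/\beta,\frac12)$. Then $\E\xi_j^N=-\nu r_j+O(1)$, and the variance of $\xi_j^N-\xi_{j-1}^N$ is at most $C(r_j-r_{j-1})$. For $K>0$, the H\'ajek--R\'enyi inequality gives
\[
\PP\Bigl[\,|\xi_j^N-\E\xi^N_j|>K+\tfrac{\alpha\beta}4r_j\ \text{ for some }j\Bigr]\le C\int_0^\infty\frac{dr}{(K+\alpha\beta r/4)^2}\le\frac{C'}{K}.
\]
Moreover,
\[
\PP[a_j^2<m_j/K\text{ for some }j]\le\sum_{m\ge1}\PP[\chi^2_{2\nu+\beta(m-1)}<m/K].
\]
This sum tends to zero as $K\to\infty$, by Chernoff's bound and dominated convergence. Both estimates are uniform in $N$. Outside these two events, \eqref{inverse} gives, for $k\le j$,
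\[
(J_N^{-1})_{jk}^2\le\frac{C_K}{m_j}\Bigl(\frac{m_j}{m_k}\Bigr)^{\alpha}\Bigl(\frac{N^2}{m_jm_k}\Bigr)^{\alpha/2}\le\frac{C_K}{m_j}\Bigl(\frac{m_j}N\Bigr)^{\alpha/2}\Bigl(\frac N{m_k}\Bigr)^{3/4}.
\]
Sum this over the $j$ with $m_j\le\varepsilon N+1$, and note that $m_1=N$ and $N^{-1}\sum_k(N/m_k)^{3/4}\le4$. The squared norms of the parts of $\phi_N$ and $M_N$ with $u>1-\varepsilon$ are then at most $C'_K(\varepsilon+1/N)^{\alpha/2}$. The same bounds show that the norms of $\phi_N$ and $M_N$ are tight, so the limits have finite norms. Letting $N\to\infty$, then $\varepsilon\to0$, then $K\to\infty$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{spectral}]
By Skorokhod's theorem we may assume that the convergence in Lemma \ref{HS} is almost sure, and that $W'$ is independent of all the pairs involved. Given these pairs, $\|(M_N-M)\dot W'\|^2$ and $\|(M_N-M)^*\dot W'\|^2$ have mean $\|M_N-M\|_{\rm HS}^2$, and $\langle\phi_N-\phi,\dot W'\rangle$ has variance $\|\phi_N-\phi\|^2$. So the left hand sides in (a) and (b) are the limits in probability of the same expressions built from $(\phi_N,M_N)$.

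We compute these expressions at finite $N$. The projection of $\dot W'$ on $\R^N$ is a standard Gaussian vector $\mathbf g$, independent of $J_N$. Write the singular value decomposition as $J_N=\sum_k\sqrt{\lambda_k}\,u_kv_k^T$, with signs chosen so that $\langle u_k,e_1\rangle=\sqrt{w_k}$. Put $\ell_{N,k}=(\beta N\lambda_k)^{-1/2}$. Then
\begin{align*}
\|x\phi_N+yM_N\dot W'\|^2&=\sum_{k\le N}\ell_{N,k}^2\Bigl(x\sqrt{\beta Nw_k}+y\langle u_k,\mathbf g\rangle\Bigr)^2,\\
\langle\phi_N,\dot W'\rangle&=\sum_{k\le N}\ell_{N,k}\sqrt{\beta Nw_k}\,\langle v_k,\mathbf g\rangle,\\
\|M_N^*\dot W'\|^2&=\sum_{k\le N}\ell_{N,k}^2\langle v_k,\mathbf g\rangle^2 .
\end{align*}
Each of the families $(\langle u_k,\mathbf g\rangle)_k$ and $(\langle v_k,\mathbf g\rangle)_k$ is standard Gaussian and independent of $J_N$. By the theorem of Dumitriu and Edelman, the weights are independent of the eigenvalues and
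\[
\bigl(\sqrt{\beta Nw_k}\bigr)_{k\le N}\law(\tau_NR_k)_{k\le N},\qquad \tau_N^2=\frac{\beta N}{R_1^2+\dots+R_N^2}.
\]
Thus the first sum has the law of $\sum_k\ell_{N,k}^2(x\tau_NR_k+yG_k)^2$. The other two have the joint law of $\tau_N\sum_k\ell_{N,k}R_kG_k$ and $\sum_k\ell_{N,k}^2G_k^2$. Here $(R_k,G_k)_k$ is independent of $(\ell_{N,k})_k$, and $\tau_N\to1$ almost surely.

The $\ell_{N,k}$, extended by zero for $k>N$, are the singular values of $M_N$. By Mirsky's inequality, their $\ell^2$ distance to the singular values $\ell_k$ of $M$ is at most $\|M_N-M\|_{\rm HS}$. In particular $(\ell_k)_k\law(\Lambda_k^{-1/2})_k$. Given the singular values,
\begin{gather*}
\E\sum_k|\ell_{N,k}^2-\ell_k^2|(R_k^2+G_k^2)=(\beta+1)\sum_k|\ell_{N,k}^2-\ell_k^2|\to0,\\
\E\Bigl(\sum_k(\ell_{N,k}-\ell_k)R_kG_k\Bigr)^2=\beta\sum_k(\ell_{N,k}-\ell_k)^2\to0 .
\end{gather*}
So we can pass to the limit in all three sums, which proves (a) and (b).
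\end{proof}

\section{Proof of Theorem \ref{life}.}\label{sec-life}

\begin{proof}[Proof of Theorem \ref{life}-(a)]
The process $g_t(z)-U_t$ solves \eqref{general}, driven by $-B$, with $\sigma=-1$ and $c=(2+\rho)/\kappa=\frac12-\nu$. With $\xi$ as in \eqref{kernel}, define
\begin{equation}\label{forward}
\hat Y_r=ye^{-\beta r/2},\qquad \hat X_r=e^{\xi_r}\Bigl(x+\int_0^re^{-\xi_s}\hat Y_s\,dW'_s\Bigr)=(x\phi+yM\dot W')(r).
\end{equation}
By It\^o's formula, $d\hat X=c\hat X\,dr+\hat X\,dW+\hat Y\,dW'$. Lemma \ref{clock} therefore gives
\begin{equation}\label{area}
T_z\law\frac1\kappa\int_0^\infty(\hat X_r^2+\hat Y_r^2)\,dr=\frac{y^2}4+\frac1\kappa\|x\phi+yM\dot W'\|^2 ,
\end{equation}
and Proposition \ref{spectral}-(a) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{life}-(b)]
Conditioning on everything except $G_1$ in \eqref{lifelaw} shows that $T_z$ has a density. Return to the construction \eqref{stationary} with $p=0$. By \eqref{Q},
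\[
dQ_r=-\beta Q_r\,dr+\sqrt{1+Q_r^2}\,d\tilde W_r .
\]
So $Q$ is a stationary nondegenerate diffusion on $\R$. It is therefore reversible, and $Q_0$ is distributed according to the normalized speed measure
\[
C_\beta(1+s^2)^{-1-\beta}\,ds,\qquad C_\beta=\frac{\Gamma(1+\beta)}{\sqrt\pi\,\Gamma(\frac12+\beta)} .
\]
By reversibility, given $Q_0=s$, the process $r\mapsto\hat Z_{-r}=e^{-\beta r/2}(Q_{-r}+i)$ solves \eqref{hat} with $\sigma=-1$ and $c=-3\beta/2$, starting from $s+i$. This value of $c$ corresponds to $\rho=-8$. By Lemma \ref{clock}, the conditional density of $t(0)$ is $f_{s+i}$. Now \eqref{tiplaw} and \eqref{pair} give
\[
\E f(\gamma(1))=C_\beta\int_\R\int_0^\infty f\Bigl(\frac{s+i}{\sqrt t}\Bigr)\frac{(1+s^2)^{-\beta}}{4t}\,f_{s+i}(t)\,dt\,ds .
\]
Substitute $z=(s+i)/\sqrt t$. Then $t=y^{-2}$, $1+s^2=|z|^2/y^2$ and $ds\,dt=2y^{-4}dx\,dy$. By scaling, $y^{-2}f_{s+i}(y^{-2})=f_z(1)$. This gives \eqref{density}.
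\end{proof}

\section{Proof of Theorem \ref{finite}.}

Write $L=L_n$ and
\[
P=(L^{-1})_{11},\qquad P_2=(L^{-2})_{11},\qquad H=\tr L^{-1},\qquad \Phi=e^{-x^2P-y^2H}.
\]
We will show that $\E\Phi$ solves the Feynman--Kac equation for the integral in \eqref{area}. This follows from two integrations by parts.

\begin{lemma}\label{parts}
For $x\in\R$ and $y>0$,
\begin{align}
\E\Bigl[\Phi\bigl(x^2P^2+y^2P_2+(\nu-1)P-\tfrac12\bigr)\Bigr]&=0,\label{ibp1}\\
\E\Bigl[\Phi\bigl(2x^2(P^2-P_2)+\beta H-n\beta P\bigr)\Bigr]&=0.\label{ibp2}
\end{align}
\end{lemma}

\begin{proof}
All the expectations are finite, since $P\le H$, $P_2\le H^2$ and $\Phi\le e^{-y^2H}$.

The tridiagonal matrix $L$ has diagonal entries $d_j=a_j^2+b_{j-1}^2$, where $b_0=0$, and off-diagonal entries $-o_j$, where $o_j=a_jb_j$. The map $(a,b)\mapsto(d,o)$ has Jacobian $2^na_n\prod_{j<n}a_j^2$. Hence $(d,o)$ has density proportional to
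\[
(\det L)^{\nu-1}e^{-\tr L/2}\prod_{j<n}o_j^{\beta(n-j)-1}
\]
on the set where $L$ is positive definite and all $o_j>0$. The derivatives of $\log\det L$, $P$ and $H$ with respect to $d_1$ are $P$, $-P^2$ and $-P_2$. Integration by parts in $d_1$ gives \eqref{ibp1}. There is no boundary term at $\det L=0$, because $H\ge P$ and, with the other entries fixed, $P$ is a positive multiple of $1/\det L$.

For \eqref{ibp2}, condition on the eigenvalues. Write $w_k=E_k/\sum_jE_j$, where the $E_k$ are independent gamma variables of shape $\beta/2$ and scale $1$. Then $P=\sum_kw_k/\lambda_k$ and $P_2=\sum_kw_k/\lambda_k^2$, while $H$ does not depend on the $E_k$. We have
\[
E_k\,\partial_{E_k}P=w_k(\lambda_k^{-1}-P),\qquad \E\bigl[E_k\,\partial_{E_k}\Phi\bigr]=\E\bigl[(E_k-\tfrac\beta2)\Phi\bigr].
\]
Divide the second identity by $\lambda_k$ and sum over $k$ to get
\[
-x^2\,\E\bigl[(P_2-P^2)\Phi\bigr]=\E\Bigl[\Bigl(P\sum_jE_j-\frac\beta2H\Bigr)\Phi\Bigr].
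\]
The sum $\sum_jE_j$ is independent of $(w_k)_k$ and has mean $n\beta/2$. This proves \eqref{ibp2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
The function $u(x,y)=\E\Phi$ is bounded, smooth for $y>0$, and tends to $1$ at the origin. Differentiating under the expectation,
\begin{multline*}
\tfrac12(x^2+y^2)u_{xx}+(\tfrac12-\nu)xu_x-\tfrac\beta2yu_y-x^2u\\
=\E\Bigl[\Phi\bigl(2x^4P^2+2x^2y^2P^2+(2\nu-2)x^2P-x^2+y^2(\beta H-P)\bigr)\Bigr].
\end{multline*}
Since $n\beta=1$, the right hand side is $2x^2$ times \eqref{ibp1} plus $y^2$ times \eqref{ibp2}, so it vanishes. With $\hat X,\hat Y$ as in \eqref{forward}, the process
\[
u(\hat X_r,\hat Y_r)\exp\Bigl(-\int_0^r\hat X_s^2\,ds\Bigr)
\]
is therefore a bounded martingale. We have $\hat Y_r\to0$, and $\hat X_r\to0$ along a sequence of times tending to infinity because $\hat X\in L^2$. So the martingale converges to $\exp(-\|\hat X\|^2)$, and $u(x,y)=\E\exp(-\|\hat X\|^2)$.

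Replacing $(x,y)$ by $\sqrt s\,(x,y)$ for $s>0$ shows that $\|\hat X\|^2$ and $x^2P+y^2H$ have the same Laplace transform. By \eqref{area}, this proves \eqref{finitelaw}. Every $\nu>0$ arises from some admissible $\rho$. Taking $x=0$ in \eqref{lifelaw} and \eqref{finitelaw} thus gives $\sum_kG_k^2/\Lambda_k\law\tr L_n^{-1}$ for every $\nu>0$. The last assertion now follows from Theorem \ref{tip}-(a).
\end{proof}

\section{Proof of Corollaries \ref{closed} and \ref{moments}.}

We will use the beta-gamma identity: if $D$ has the Beta$(d/2,d'/2)$ law and is independent of $\chi^2_{d+d'}$, then $D\chi^2_{d+d'}\law\chi^2_d$. Note also that for $A>0$, the density of $A/\chi^2_{2\mu}$ at the point $w/4$ is
\begin{equation}\label{invgamma}
\frac4w\cdot\frac{h^\mu e^{-h}}{\Gamma(\mu)},\qquad h=\frac{2A}{w}.
\end{equation}

\begin{proof}[Proof of Corollary \ref{closed}-(a)]
Here $n=1$, $L_1\law\chi^2_{2\nu}$ and $\nu=-\rho/4$, so \eqref{finitelaw} is the stated law of $T_z$. For $\rho=-8$, \eqref{invgamma} gives $f_z(1)=|z|^4w^{-3}e^{-|z|^2/(2w)}$. The constant in \eqref{density} is $1/\pi$.
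\end{proof}

\begin{proof}[Proof of Corollary \ref{closed}-(b)]
Here $n=2$ and $\beta=\frac12$. Put $\tilde a^2=a_2^2+b_1^2$ and $D=a_2^2/\tilde a^2$. Then $P=1/(Da_1^2)$ and $H=P+a_2^{-2}$, so \eqref{finitelaw} becomes
\begin{equation}\label{two}
T_z\law\frac{y^2}4+\frac1{8D}\left(\frac{|z|^2}{a_1^2}+\frac{y^2}{\tilde a^2}\right).
\end{equation}
The variables $a_1^2$, $\tilde a^2$ and $D$ are independent. The first two are $\chi^2_{2\nu+1/2}$ variables, and $D$ is Beta$(\nu,\frac14)$. For $d=1,3,5$ and $v\ge0$, the expectation $\E\exp(-v^2/(2\chi_d^2))$ equals, respectively,
\begin{equation}\label{laplace}
e^{-v},\qquad(1+v)e^{-v},\qquad(1+v+v^2/3)e^{-v}.
\end{equation}
Write $\ell=|z|+y$.

If $\rho=0$, then $\nu=\frac14$. By \eqref{laplace}, the bracket in \eqref{two} has the law of $\ell^2/\chi_1^2$. Since $D\chi^2_1\law\chi^2_{1/2}$, we obtain $T_z\law y^2/4+\ell^2/(8\chi^2_{1/2})$. This is the formula for $\PP[z\in K_t]$.

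If $\rho=-8$, then $\nu=\frac54$. The Laplace transform of the bracket at $v^2/2$ is
\[
(1+\ell v+y|z|v^2)e^{-\ell v}.
\]
By \eqref{laplace}, the bracket is distributed as $\ell^2/\chi_5^2$ with probability $3y|z|/\ell^2$, and as $\ell^2/\chi_3^2$ otherwise. We have $D\chi_3^2\law\chi^2_{5/2}$. For $s\ge0$, moreover,
\[
\E(D\chi_5^2)^s=\bigl(1+\tfrac{2s}3\bigr)\E(\chi^2_{5/2})^s,\qquad \E(\chi^2_{9/2})^s=\bigl(1+\tfrac{4s}5\bigr)\E(\chi^2_{5/2})^s .
\]
So the law of $D\chi_5^2$ is the mixture of $\chi^2_{9/2}$ and $\chi^2_{5/2}$ with weights $\frac56$ and $\frac16$. Altogether, $T_z-y^2/4$ is distributed as $\ell^2/(8\chi^2_{9/2})$ with probability $5y|z|/(2\ell^2)$, and as $\ell^2/(8\chi^2_{5/2})$ otherwise. By \eqref{invgamma},
\[
f_z(1)=\frac{4\,h^{5/4}e^{-h}}{\Gamma(5/4)\,w}\left(1+\frac{5y|z|}{2\ell^2}\Bigl(\frac{4h}5-1\Bigr)\right).
\]
The constant in \eqref{density} is $\frac14$, and the stated density follows.
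\end{proof}

\begin{remark}
The laws of $T_z$ in Corollary \ref{closed} can be checked without random matrices. For $\sigma=-1$, equation \eqref{hat} gives
\[
d|\hat Z|=\hat X\,d\tilde W+\frac{2c\hat X^2+(1-\beta)\hat Y^2}{2|\hat Z|}\,dr .
\]
Use the clock $\int\hat X^2dr$. If $\kappa=4$, then $|\hat Z|$ is a Bessel process of dimension $1+2c$. If $\kappa=8$ and $\rho=0$, then $|\hat Z|+\hat Y$ is a Bessel process of dimension $3/2$. In both cases \eqref{real} applies.
\end{remark}

\begin{proof}[Proof of Corollary \ref{moments}]
We have $\theta=\beta/2$ and $\nu=2\theta+\frac12$, and the assumption on $\kappa$ says that $m<\nu$. By Theorem \ref{tip}-(a), the moment in question is $\beta^m\,\E A^m$, where $A=\sum_kG_k^2/\Lambda_k$. In Section \ref{sec-prop} we showed that $A$ is the limit in law of $A_N=\sum_k\ell_{N,k}^2G_k^2$.

We first check that the moments converge. By \eqref{inverse},
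\[
|J_N^{-1}e_j|^2=a_j^{-2}\bigl(1+b_j^2|J_N^{-1}e_{j+1}|^2\bigr).
\]
Backward induction on $j$ and the beta-gamma identity show that $|J_N^{-1}e_j|^2\law1/\chi^2_{2\nu}$ for every $j$. Since $\sum_k\ell_{N,k}^2=(\beta N)^{-1}\sum_j|J_N^{-1}e_j|^2$, Minkowski's inequality shows that $A_N$ is bounded in $L^s$ for $m<s<\nu$. Hence $\E A_N^m\to\E A^m$.

To compute $\E A_N^m$ we use the monic Jack polynomials $P_\mu$ of parameter $1/\theta$, as is done for inverse moments in \cite{FLD}. We need three known identities, see \cite[Chapter VI.10]{Mac}, \cite{Kad} and \cite[Chapters 12 and 13]{For}. The first two are
\begin{align}
\prod_k(1-x_k)^{-1/2}&=\sum_\mu P_\mu(x)\prod_{(i,j)\in\mu}\frac{j-\frac12-\theta(i-1)}{\mathsf a+\theta\mathsf l+1},\label{jack1}\\
P_\mu(1^N)&=\prod_{(i,j)\in\mu}\frac{\theta N+j-1-\theta(i-1)}{\mathsf a+\theta\mathsf l+\theta}.\label{jack2}
\end{align}
The third states that the integral of $P_\mu(\lambda)$ against the weight \eqref{laguerre} equals
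\begin{equation}\label{jack3}
c_{N,\theta}\,P_\mu(1^N)\prod_{i=1}^N2^{\mu_i+\nu}\,\Gamma\bigl(\mu_i+\nu+\theta(N-i)\bigr),
\end{equation}
where $c_{N,\theta}$ does not depend on $\mu$ or $\nu$.

Let $|\mu|=m\le N$ and $\tilde\mu_i=m-\mu_{N+1-i}$. Then $P_\mu(1/\lambda)=P_{\tilde\mu}(\lambda)\prod_k\lambda_k^{-m}$. Apply \eqref{jack3} to $\tilde\mu$, with $\nu-m>0$ in place of $\nu$, and divide by the total mass of \eqref{laguerre}. This gives
\[
\E P_\mu(1/\lambda)=2^{-m}P_\mu(1^N)\prod_{(i,j)\in\mu}\frac1{\nu+\theta(i-1)-j}.
\]
Since $\ell^2_{N,k}=1/(2\theta N\lambda_k)$, we deduce from \eqref{jack2} that
\[
\lim_{N\to\infty}\E P_\mu(\ell_{N,1}^2,\dots,\ell_{N,N}^2)=4^{-m}\prod_{(i,j)\in\mu}\frac{1}{(\mathsf a+\theta\mathsf l+\theta)(\nu+\theta(i-1)-j)}.
\]
Finally, $\E[A_N^m\mid\lambda]/m!$ is the coefficient of $t^m$ in $\prod_k(1-2t\ell_{N,k}^2)^{-1/2}$. Expand this product by \eqref{jack1}, take expectations, let $N\to\infty$ and multiply by $\beta^m=(2\theta)^m$. The result is the stated formula.
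\end{proof}

\end{document}
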